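# The cohomology of volume-preserving and symplectic vector fields, via the Lie $n$-algebra of currents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use the Poisson $L_\infty$-algebra of Noether currents to extend Gelfand–Fuks theory to volume-preserving and symplectic vector fields. In every dimension, the cohomology of the formal Lie algebras is finite-dimensional in each degree and infinite-dimensional in total. On closed manifolds we prove the analogue of the Bott–Segal–Haefliger theorem in all degrees. For a volume form we compute the answer explicitly up to roughly the dimension of the manifold. Degree two of this computation is Roger's conjecture.

## 1. Introduction

Let $M$ be a closed connected manifold of dimension $n\ge2$ with a closed $(p+2)$-form $\omega$. Let $\mathfrak X$ be the Lie algebra of vector fields preserving $\omega$, and $\mathfrak X_H$ the ideal of fields $X$ with $\iota_X\omega$ exact.

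Sati and Schreiber [SS] identify the Noether currents of a $p$-brane with WZW curvature $\omega$ with the Poisson Lie $(p+1)$-algebra $L$ of [R, FRS]. It is a central extension of $\mathfrak X_H$, and its central terms are the brane charges. Which other charges can occur? Central extensions by $\mathbb R$ placed in degree $q-2$ are classified by $H^q$. So the question asks for the whole continuous cohomology of $L$, $\mathfrak X_H$ and $\mathfrak X$.

We treat the two cases in which contraction $TM\to\Lambda^{p+1}T^*M$ is an isomorphism. Throughout, **$\omega$ is a symplectic form ($p=0$) or a volume form ($p=n-2$).** We do not treat the super-cocycles of [SS].

Let $\omega_0$ be the constant model of $\omega$ on $V=\mathbb R^n$. Let $\mathfrak g=\prod_{w\ge-1}\mathfrak g_w$ be the Lie algebra of formal vector fields preserving $\omega_0$. The *weight* $w$ part $\mathfrak g_w$ has coefficients of degree $w+1$, and $\mathfrak g_0$ is $\mathfrak{sp}_n$ or $\mathfrak{sl}_n$. Cochains are graded by the total weight of their arguments. Let $K$ be $U(n/2)$ or $SO(n)$, and let $P\to M$ be a compatible $K$-frame bundle. All Lie algebra cohomology is continuous, with trivial real coefficients.

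### Previous results

For the algebra of all vector fields, Gelfand and Fuks [GF] proved finite-dimensionality in each degree. Haefliger [H1] and Bott–Segal [BS] identified the cohomology with that of a space of sections, and Hennion–Kapranov [HK] proved an algebraic version. The local step in this theory uses the Euler vector field, which does not preserve $\omega_0$. For our algebras, the best results known to me are the following.

- **Low degrees and weights.** Guillemin–Shnider [GS] and Vey [V] obtained stable-range results for formal algebras. In the symplectic case, Gelfand–Kalinin–Fuks [GKF] computed the part of non-positive weight, and found an exotic class of positive weight for $n=2$.
- **Total dimension.** Perchik [P] found finitely many further classes for $n=2$ by computing Euler characteristics; see also [KM]. Whether $H^*(\mathfrak g)$ is infinite-dimensional appears to have remained open even for $n=2$.
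- **Finiteness in each degree.** Fuchs [F] proved this for $n=2$. Feigin–Kanel-Belov–Khoroshkin [FKK] proved it for graded subalgebras of finite codimension in all formal vector fields. This class does not contain $\mathfrak g$.
- **Closed manifolds.** The cohomology was known through degree two. This is due to Janssens–Vizman [JV] for symplectic forms and Janssens–Ryvkin–Vizman [JRV] for volume forms; the latter proved Roger's 1995 conjecture. Some higher classes were studied at the group level by McDuff [Mc].

### New results

**Theorem A.** *In both cases and for every $n$:*

1. *$H^q(\mathfrak g)$ is finite-dimensional for every $q$.*
2. *$H^*(\mathfrak g)$ is infinite-dimensional. More precisely, the Euler characteristic $\chi_w$ of the weight $w$ part of $H^*(\mathfrak g,\mathfrak g_0)$ satisfies*
$$\limsup_{w\to\infty}\ w^{-n/(n+1)}\log|\chi_w|>0 .$$

**Theorem B.** *There are $L_\infty$-morphisms*
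$$\mathfrak X\to\mathfrak s,\qquad \mathfrak X_H\to\mathfrak s_H,\qquad L\to\mathfrak s_L$$
*inducing isomorphisms of cohomology rings. The targets are built by the universal formula (5.2) from the de Rham algebra of $M$, the form $\omega$ and the characteristic forms of $P$. The cohomology of each of $\mathfrak X$, $\mathfrak X_H$ and $L$ is finite-dimensional in every degree.*

Consider the bundle associated to $P$ whose fibre is the real homotopy type with cochain algebra $C^*(\mathfrak g)$. Then $\mathfrak s$ is the Sullivan–Haefliger model [H2] for the component of its space of sections determined by $[\omega]$. Thus Theorem B is the Bott–Segal–Haefliger theorem for these geometries.

Write $\Lambda$ for the free graded-commutative algebra.

**Theorem C.** *Let $\omega$ be a volume form and $n\ge3$. Put $P_{\mathbb C}=P\times_{SO(n)}SU(n)$. Let $N=n$ for odd $n$, and $N=n-2$ for even $n$. In degrees $\le N$,*
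$$H^*(\mathfrak X)\cong\Lambda\big(H^{\ge1}(P_{\mathbb C})\big),\qquad H^*(\mathfrak X_H)\cong\Lambda\big(H^{\ge2}(P_{\mathbb C})\big),$$
$$H^*(L)\cong\Lambda\big(H^*(\Omega(P_{\mathbb C})/\Omega(M))\big).$$
*The pullback of $[\alpha]\in H^j(M)$ corresponds, up to a nonzero constant, to the cocycle $\int_M\alpha(X_1,\dots,X_j)\,\omega$.*

In degree two this recovers $H^2(\mathfrak X_H)\cong H^2(M)$ from [JRV]. The displayed cocycles with $j\ge2$ are the brane-charge cocycles of [SS]. In the stated range, they are trivial when $[\alpha]$ lies in the Pontryagin ideal. There are also further charges, coming from $H^*(SU(n))$. For example, $H^1(L)=H^2(L)=0$, but $H^3(L)\cong\mathbb R$ for $n\ne4$.

### Method

Unlike $\mathfrak X$, the algebra $L$ is the space of all sections of a graded vector bundle. Potentials are used for the same reason in [JRV]. We apply to $L$ the diagonal filtration of [GF], both in its smooth form and in the algebraic form studied in [HK]. The algebraic form shows that the direct sum of the weight components of homology equals their direct product, which forces finiteness. Infinite-dimensionality comes from a saddle-point analysis of Perchik's generating function.

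## 2. The Poisson $L_\infty$-algebra

All $L_\infty$-algebras $\mathfrak h$ lie in homological degrees $\ge0$. We write $(C^*(\mathfrak h),\delta)$ for the continuous graded-symmetric multilinear forms on $\mathfrak h[1]$. The *arity* of a cochain is its number of arguments. A bar denotes the part of positive arity.

The algebra $C^*(\mathfrak h;\Omega(M))$ of form-valued cochains is taken with the trivial action and differential $d+\delta$. A subscript $j$ denotes the $j$-form component. When a Lie algebra acts on a manifold, let $\iota$ be the derivation that contracts a form with a new argument. For invariant forms $\alpha$, Cartan's formulas give
$$(d+\delta)\,e^{-\iota}\alpha=e^{-\iota}d\alpha .\tag{2.1}$$

Call $\mathbf u\in\bar C^*(\mathfrak h;\Omega(M))$ a *flux* if it is closed of total degree $p+2$ and $\mathbf u_{p+1}\colon\mathfrak h_0\to\Omega^{p+1}_{\rm cl}(M)$ is onto. Let $\mathfrak h_H$ be the ideal on which $\mathbf u_{p+1}$ is exact. Define $\mathfrak h_L$ by adjoining $\Omega^j(M)$ in degree $p-j$ for $0\le j\le p$, with tautological linear cochain $\mathbf b$, subject to
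$$(d+\delta)\mathbf b=\mathbf u .\tag{2.2}$$
The $(p+1)$-form component of (2.2) is the constraint $d\mathbf b_p=\mathbf u_{p+1}$. The other components define the brackets. Thus $\mathfrak h_L$ is a central extension of $\mathfrak h_H$ by the abelian algebra
$$\mathfrak z=(\Omega^0\to\dots\to\Omega^{p-1}\to\Omega^p_{\rm cl}).$$

For $\mathfrak h=\mathfrak X$ and $\mathbf u=e^{-\iota}\omega-\omega$, the algebra $\mathfrak h_L$ is the algebra $L$ of [R, FRS, SS], up to sign conventions. In our two cases $L_i=\Omega^{p-i}(M)$.

Hodge theory splits the extension as a topological vector space. It also gives a continuous deformation retraction of $\mathfrak z$ onto its finite-dimensional homology. Filter cochains by their degree in $\mathfrak h_H$. Since $\mathbf u_j$ has cochain degree $\ge2$ for $j\le p$, we get a first-quadrant spectral sequence
$$E_2=H^*(\mathfrak h_H)\otimes H^*(C^*(\mathfrak z))\ \Longrightarrow\ H^*(\mathfrak h_L).\tag{2.3}$$
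We use Zeeman's comparison theorem: if a map of such spectral sequences, of product form on $E_2$, is an isomorphism on two of base, fibre and abutment, then it is an isomorphism on the third.

**Lemma 2.1.** *Let $\mathfrak h\to\mathfrak h'$ be a continuous $L_\infty$-morphism that pulls back flux to flux. If $\mathfrak h_L\to\mathfrak h'_L$ is a cohomology isomorphism, so are $\mathfrak h_H\to\mathfrak h'_H$ and $\mathfrak h\to\mathfrak h'$.*

*Proof.* The first assertion is the comparison theorem for (2.3). For the second, note that $\mathfrak h/\mathfrak h_H=H^{p+1}(M)$. Filter $C^*(\mathfrak h)$ by powers of the ideal generated by the closed 1-cochains $H^{p+1}(M)^*$. This filtration is finite and natural, with quotients $\Lambda^iH^{p+1}(M)^*\otimes C^*(\mathfrak h_H)$. ∎

The same construction with formal forms gives a central extension $\hat L$ of $\mathfrak g$. Give $x^\alpha dx^I\in\hat L$ the weight $|\alpha|+|I|-p-2$; the brackets preserve weight.

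Let $b\in C^{p+1}(\hat L)$ be the value of $\mathbf b_0$ at the origin. Then $u=\delta b\in C^{p+2}(\mathfrak g)$ is, up to sign, $\omega_0$ evaluated on the constant terms of the arguments. By the formal Poincaré lemma, (2.3) becomes
$$E_2=H^*(\mathfrak g)\otimes\Lambda(b)\ \Longrightarrow\ H^*(\hat L).\tag{2.4}$$
In particular, the inclusion $C^*(\mathfrak g)\otimes\Lambda(b)\subset C^*(\hat L)$ is a quasi-isomorphism.

## 3. The diagonal tower

We work in two settings at once:

- *Smooth:* $M$ is closed and $\mathcal O=C^\infty(M)$.
- *Polynomial:* $M=V$, $\mathcal O=\mathbb R[V]$, bundles are trivial and sections are polynomial.

A *local algebra* is a graded vector bundle $E$, of finite rank in each degree, whose sections form an $L_\infty$-algebra with polydifferential brackets. A *local morphism* has polydifferential components. The reduced chain complex of $E$ is
$$\bar C_*(E)=\bigoplus_{r\ge1}\Gamma(M^r;E[1]^{\boxtimes r})^{S_r}.$$
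Its degree $q$ part involves only $r\le q$.

Let $\mathcal P(E)$ be the complex of polydifferential cochains of positive arity with values in $\mathcal O$, with differential $\delta$. It is a complex of $\mathcal O$-modules.

### Formal sections

For a closed subset $Z$, let $\hat\Gamma(Z)$ denote formal sections of a given bundle along $Z$. In the smooth setting these are sections modulo those vanishing to infinite order on $Z$. In the polynomial setting they form the completion at the ideal of $Z$.

Suppose that $Z,Z'$ are, locally and in a common chart, finite unions of linear subspaces. Then
$$0\to\hat\Gamma(Z\cup Z')\to\hat\Gamma(Z)\oplus\hat\Gamma(Z')\to\hat\Gamma(Z\cap Z')\to0\tag{3.1}$$
is exact. In the smooth setting this is Łojasiewicz's theorem for regularly situated sets [Ma, Ch. I, §5]. In the polynomial setting, take the inverse limit of
$$0\to S/(I^m\cap J^m)\to S/I^m\oplus S/J^m\to S/(I^m+J^m)\to0,$$
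where $S$ is the polynomial ring and $I,J$ are the two ideals. The transition maps are onto, and Artin–Rees shows that the ideals $I^m\cap J^m$ define the $(I\cap J)$-adic topology.

### The tower

Let $Z^r_k\subset M^r$ consist of the tuples with at most $k$ distinct entries. Put
$$C^{(k)}=\bigoplus_{r\ge1}\hat\Gamma(Z^r_k;E[1]^{\boxtimes r})^{S_r}.$$
Then $C^{(0)}=0$, and $\bar C_*(E)\to C^{(k)}$ is an isomorphism in degrees $\le k$.

For $\mathbf r=(r_1,\dots,r_k)$ with all $r_i\ge1$ and sum $r$, let $e_{\mathbf r}\colon M^k\to M^r$ repeat the $i$th entry $r_i$ times. For $Y\subset M^k$ closed, put
$$D_k(Y)=\bigoplus_{\mathbf r}\hat\Gamma(e_{\mathbf r}Y;E[1]^{\boxtimes r})^{S_{r_1}\times\dots\times S_{r_k}}.$$
This is a completion of the $k$th tensor power of $\bar C_*(E)$. The chain differential and the maps induced by local morphisms consist of differential operators followed by restrictions to diagonals. They therefore act on $C^{(k)}$ and $D_k(Y)$.

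Let $F_k=Z^k_{k-1}$ be the fat diagonal in $M^k$.

**Lemma 3.1.** *There is a natural exact sequence of complexes*
$$0\to C^{(k)}\to C^{(k-1)}\oplus D_k(M^k)^{S_k}\to D_k(F_k)^{S_k}\to0 .$$

*Proof.* The set $Z^r_k$ is the union of $Z^r_{k-1}$ and the diagonals $\Delta_\pi\cong M^k$, where $\pi$ runs over partitions of $\{1,\dots,r\}$ into $k$ blocks. Distinct $\Delta_\pi$ meet only inside $Z^r_{k-1}$, and $\Delta_\pi\cap Z^r_{k-1}\cong F_k$. Adding the $\Delta_\pi$ one at a time and using (3.1) gives an exact sequence
$$0\to\hat\Gamma(Z^r_k)\to\hat\Gamma(Z^r_{k-1})\oplus\bigoplus_\pi\hat\Gamma(\Delta_\pi)\to\bigoplus_\pi\hat\Gamma(\Delta_\pi\cap Z^r_{k-1})\to0 .$$
Take $S_r$-invariants and sum over $r$. The resulting maps are restrictions and completions of the iterated reduced coproduct of $\bar C_*(E)$. Hence they are chain maps. ∎

Write $\hat\Omega^a(Y)$ for formal $a$-forms on $M^k$ along $Y$.

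**Lemma 3.2.** *There is a natural quasi-isomorphism from $D_k(Y)$ to a double complex with columns*
$$\operatorname{Hom}_{\mathcal O^{\otimes k}}\big(\mathcal P(E)^{\otimes k},\hat\Omega^a(Y)\big),\qquad 0\le a\le kn,$$
*whose vertical differential is induced by $\delta$.*

*Proof.* For each $\mathbf r$, take formal sections of $\Lambda T^*M^k\boxtimes E[1]^{\boxtimes r}$ along
$$\{(x,y)\in M^k\times M^r: x\in Y,\ y=e_{\mathbf r}x\}.$$
Take invariants and sum over $\mathbf r$. The two differentials are the de Rham differential in $x$ and the chain differential in $y$. We describe these sections by two Taylor expansions, using Borel's lemma in the smooth setting.

First, choose a coordinate projection $\rho\colon M^r\to M^k$ with $\rho e_{\mathbf r}=\mathrm{id}$, and expand in $x$ about $\rho(y)$. Each row becomes a formal de Rham complex with coefficients in $\hat\Gamma(e_{\mathbf r}Y)$. By the formal Poincaré lemma, pullback from $D_k(Y)$ is a quasi-isomorphism.

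Second, expand in $y$ about $e_{\mathbf r}x$. Such a Taylor series is the same as a linear functional on polydifferential operators: apply the $i$th operator in the $i$th block of variables and evaluate at $x_i$. This identifies the columns. ∎

**Proposition 3.3.** *In the smooth setting, let $E\to E'$ be a local morphism such that $\mathcal P(E')\to\mathcal P(E)$ is an $\mathcal O$-linear homotopy equivalence. Then it induces an isomorphism on the continuous cohomology of global sections.*

*Proof.* It induces homotopy equivalences of the columns in Lemma 3.2, hence quasi-isomorphisms on each $D_k(Y)$. By Lemma 3.1 and induction, it induces quasi-isomorphisms on each $C^{(k)}$, and so on $\bar C_*$.

By the kernel theorem, $\bar C^*$ is the continuous dual of the Fréchet complex $\bar C_*$. The dual of an exact Fréchet complex is exact, by the open mapping and Hahn–Banach theorems. Apply this to the mapping cone. ∎

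## 4. Finiteness of the formal cohomology

Let $\mathfrak t=\mathfrak g_{-1}=V$ be the translations.

**Lemma 4.1.** *The action of $\mathfrak t\oplus\mathfrak g_0$ by Lie derivatives is trivial on $H^*(\hat L)$.*

*Proof.* The action preserves the filtration defining (2.4). It is trivial on $E_2$, because it is inner on $\mathfrak g$ and trivial on constant functions. So it acts on each $H^q(\hat L)$ through a nilpotent Lie algebra. But $\mathfrak t\oplus\mathfrak g_0$ is perfect. ∎

**Proof of Theorem A(1).** Take $E=L$ in the polynomial setting. Then $\mathcal P(L)=\mathcal O\otimes\bar C^*(\hat L)$, and the double complex of Lemma 3.2 is
$$\operatorname{Hom}_{\mathbb R}\big(\bar C^*(\hat L)^{\otimes k},\hat\Omega^*(Y)\big).$$
In the coordinates $(x,\,y-e_{\mathbf r}x)$, its horizontal differential is $d-\sum dx_i^j\,\partial_{i,j}$. Here $\partial_{i,j}$ is the $j$th translation acting in the $i$th block.

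Take vertical homology first. By Lemma 4.1 the translation terms disappear, and the second page of the spectral sequence is
$$\operatorname{Hom}_{\mathbb R}\big(\bar H^*(\hat L)^{\otimes k},H^*(\hat\Omega(Y))\big).$$
The spectral sequence converges because there are finitely many columns.

If $Y$ is a nonempty finite union of linear subspaces, then $H^*(\hat\Omega(Y))=\mathbb R$. Indeed, its ideal $I$ is homogeneous, so the radial Poincaré homotopy preserves $I^m\Omega$ and extends to the completion. Consequently the restrictions
$$D_k(V^k)\to D_k(F_k)\quad(k\ge2),\qquad D_1(V)\to D_1(\{0\})$$
are quasi-isomorphisms. By Lemma 3.1, so is $C^{(k)}\to C^{(k-1)}$ for every $k\ge2$. The tower stabilizes in each degree, and $C^{(1)}=D_1(V)$. Therefore
$$\bar C_*(L)\longrightarrow D_1(\{0\})$$
is a quasi-isomorphism.

This map is the inclusion of polynomial chains into formal chains. In terms of weights it is $\bigoplus_w\bar C_{*,w}\to\prod_w\bar C_{*,w}$. So for every $q$, the inclusion
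$$\bigoplus_wH_{q,w}\longrightarrow\prod_wH_{q,w}$$
is an isomorphism. Hence only finitely many $H_{q,w}$ are nonzero. Each $\bar C_{q,w}$ is finite-dimensional, so $\bar H^q(\hat L)=\bigoplus_w(H_{q,w})^*$ is finite-dimensional.

Now use (2.4) and induction on $q$. The space $H^q(\mathfrak g)$, modulo the images of differentials from earlier columns, embeds in $H^q(\hat L)$. Those images are finite-dimensional by induction. ∎

We also need a connectivity estimate. Its proof uses freeness over the translations, a classical device in the stable-range theory (compare [GS, V]).

**Lemma 4.2.** *We have $\bar H^q(\hat L)=0$ for $q\le n$.*

*Proof.* The arity $r$ part of $\bar C^*(\hat L)$ is a direct summand of $\operatorname{Sym}(V^r)\otimes U^{\otimes r}$, where $U$ is the dual of the fibre of $L$. The algebra $\operatorname{Sym}(\mathfrak t)$ acts through the diagonal $V\to V^r$, so this summand is projective.

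Hence $H^a(\mathfrak t;\bar C^q(\hat L))$ vanishes for $a\ne n$. For $a=n$ it equals $\Lambda^n\mathfrak t^*\otimes Q^q$, where $Q=\bar C^*(\hat L)/\mathfrak t\,\bar C^*(\hat L)$. Lemma 4.1 gives a spectral sequence
$$E_2^{a,q}=\Lambda^a\mathfrak t^*\otimes\bar H^q(\hat L)\ \Longrightarrow\ \Lambda^n\mathfrak t^*\otimes H^{a+q-n}(Q).\tag{4.1}$$
If $q$ is least with $\bar H^q(\hat L)\ne0$, then $E_2^{0,q}$ survives. Since $Q$ lies in degrees $\ge1$, we get $q\ge n+1$. ∎

## 5. The local-to-global theorem

### The universal model

Let $\mathcal W$ be the Weil algebra of $K$, and let $R=\mathcal W_{\rm basic}=H^*(BK)$. Put
$$A=(\mathcal W\otimes C^*(\mathfrak g))_{\rm basic}.$$
The cocycle $u$ is basic. Choose a relative minimal Sullivan model [FHT, §14] for $R\otimes\Lambda(u)\to A$:
$$(R\otimes\Lambda(u)\otimes\Lambda W,\,D)\ \xrightarrow{\ \simeq\ }\ A.\tag{5.1}$$

Filter the source by degree in $R$ and the target by degree in $\mathcal W$. The target has $E_2=R\otimes H^*(\mathfrak g)$. By the comparison theorem, the map on fibres
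$$\Lambda(u)\otimes\Lambda W\to C^*(\mathfrak g)^K\subset C^*(\mathfrak g)$$
is a quasi-isomorphism. Adjoining $b$ with $\delta b=u$ gives a quasi-isomorphism
$$B:=\Lambda(b,u)\otimes\Lambda W\longrightarrow C^*(\hat L)$$
with $K$-invariant image.

Since $\Lambda(b,u)$ is contractible, the quotient $\Lambda W$ is a minimal model of $C^*(\hat L)$. By Section 4, **$W$ is finite-dimensional in each degree and lies in degrees $\ge n+1$.** Fix a homogeneous basis of $W$. By minimality, for each basis element $y$ the differential $Dy$ involves only $R$, $u$ and basis elements of smaller degree.

### The algebra $\mathfrak s$

Choose a connection $\nabla$ on $P$. The graded space $\mathfrak s$ is the sum of:

- the truncated complex $\Omega^0\oplus\dots\oplus\Omega^p\oplus\Omega^{p+1}_{\rm cl}$, with $j$-forms in degree $p+1-j$ and tautological cochain $\mathbf u$;
- a copy of $\Omega^*(M)$ for each basis element $y$, with $j$-forms in degree $|y|-1-j\ge0$ and tautological cochain $\mathbf y$.

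The brackets are defined by
$$(d+\delta)\mathbf u=0,\qquad (d+\delta)\mathbf y=Dy\,\big|_{\,c\mapsto c(\nabla)\ (c\in R),\ \ u\mapsto\omega+\mathbf u,\ \ y'\mapsto\mathbf y'} .\tag{5.2}$$
There is no term of arity zero, since it would be a form of degree $|y|+1>n$. The $L_\infty$ identities follow from $D^2=0$.

The cochain $\mathbf u$ is a flux, so Section 2 defines $\mathfrak s_H$ and $\mathfrak s_L$. In $\mathfrak s_L$, the component $\mathbf u_{p+1}=d\mathbf b_p$ is redundant and all other components are unconstrained. Hence $\mathfrak s_L$ is a local algebra.

### The morphism

We follow the construction in [H1]. Let $\tilde P\to M$ be the bundle of formal coordinate systems taking $\omega$ to $\omega_0$. Its canonical flat $\mathfrak g$-valued 1-form maps $C^*(\mathfrak g)$ to the $\mathfrak X$-invariant forms on $\tilde P$, and sends $u$ to $\omega$. Since $\tilde P/K\to M$ has contractible fibres, we may choose an equivariant lift $P\to\tilde P$.

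Apply $e^{-\iota}$ and restrict forms to $P$. By (2.1) this gives a map of differential graded algebras
$$C^*(\mathfrak g)\to C^*(\mathfrak X;\Omega(P)).$$
It commutes with the action of $K$ and with contractions by its Lie algebra. Its 0-form component evaluates a cochain on Taylor series in the chosen coordinates. Combining it with the Chern–Weil map of $\nabla$ and taking basic elements gives
$$\phi\colon A\to C^*(\mathfrak X;\Omega(M)),\qquad \phi(c)=c(\nabla),\quad\phi(u)=e^{-\iota}\omega .$$

All values of $\phi$ are polydifferential. Also, $\phi(y)$ has no term of arity zero, because $|y|>n$. Therefore
$$\mathbf u\mapsto e^{-\iota}\omega-\omega,\qquad\mathbf y\mapsto\phi(y)$$
defines a flux-preserving $L_\infty$-morphism $\mathfrak X\to\mathfrak s$. It induces a local morphism $f\colon L\to\mathfrak s_L$.

**Proof of Theorem B.** By Lemma 2.1 and Proposition 3.3, the three isomorphisms follow once $f^*\colon\mathcal P(\mathfrak s_L)\to\mathcal P(L)$ is an $\mathcal O$-linear homotopy equivalence.

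The 0-form components $\mathbf b_0,\mathbf u_0,\mathbf y_0$ define a chain map
$$i\colon\mathcal O\otimes\bar B\to\mathcal P(\mathfrak s_L).$$
We show that both $f^*i$ and $i$ are $\mathcal O$-linear homotopy equivalences.

*The map $f^*i$.* The complex $\mathcal P(L)$ consists of the finite-order sections of $P\times_K\bar C^*(\hat L)$. The map $f^*i$ is associated to the equivariant quasi-isomorphism $\bar B\to\bar C^*(\hat L)$. Locally finite $K$-modules are semisimple, so this is an equivariant homotopy equivalence. The claim follows by passing to associated bundles.

*The map $i$.* Give $\mathbf b$ and $\mathbf u$ *height* zero, and give $\mathbf y$ height $|y|$. Consider any term of $\delta$ other than the de Rham differential and $\mathbf b\mapsto\mathbf u$. It either raises arity, or preserves arity and lowers total height. Filter source and target accordingly. The filtration is split and is finite in each degree.

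The associated graded complexes are reduced symmetric algebras over $\mathcal O$ on their linear parts. On both sides, the linear part in $(\mathbf b,\mathbf u)$ is contractible. For each $y$, the map on linear parts is
$$\mathcal O\hookrightarrow\operatorname{Diff}(\Omega^*(M),\mathcal O).$$
The target is the Spencer resolution of $\mathcal O$, a bounded complex of projective modules. So this inclusion is a homotopy equivalence.

Thus the associated graded of the cone of $i$ is contractible. Lift a contraction to an $\mathcal O$-linear operator $h$ on the cone. The chain map $\delta h+h\delta$ is unipotent in each degree, hence invertible. So the cone is contractible.

*Finiteness.* Apply the same filtration to the global cochains of $\mathfrak s$, $\mathfrak s_H$ or $\mathfrak s_L$. The associated graded is the cochain algebra of an abelian algebra. Up to a contractible summand, that algebra is a sum of shifted, possibly truncated, de Rham complexes, with finitely many contributing to each degree. By Hodge theory, its cochain cohomology is free on a positively graded space that is finite-dimensional in each degree. ∎

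## 6. Volume forms in low degrees

Let $\omega$ be a volume form. The least weight in $C^*(\mathfrak g)$ is $-n$. That component is $u\cdot\Lambda\mathfrak g_0^*$, a square-zero subcomplex isomorphic to $C^*(\mathfrak{sl}_n)$ shifted by $n$.

**Proposition 6.1.** *The inclusion $\mathbb R\oplus u\cdot\Lambda\mathfrak g_0^*\subset C^*(\mathfrak g)$ is injective on cohomology, and is an isomorphism in degrees $\le2n$.*

*Proof.* The subcomplex is a direct summand, which gives injectivity. The group $SL(V)$ acts trivially on cohomology, so only weights divisible by $n$ occur. It remains to exclude weights $\ge0$ in degrees $1,\dots,2n$.

*Step 1: a nonzero $SL(V)$-invariant of positive weight in $Q$ has arity $\ge n+1$.* Identify forms with polyvector fields using $\omega_0$. Then $GL(V)$ acts on $\hat L$, and a scalar $\lambda$ acts on cochains of weight $w$ by $\lambda^w$. The arity $r$ part of $Q$ embeds in a sum of representations
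$$\operatorname{Sym}(V^{r-1})\otimes(V^*)^{\otimes J}.$$
An invariant of positive weight gives a nonzero equivariant map
$$(\Lambda^nV)^{\otimes m}\otimes V^{\otimes J}\to\operatorname{Sym}(V^{r-1}),\qquad m\ge1 .$$
Every Young diagram on the left has $n$ rows. By the Cauchy formula, every diagram on the right has at most $r-1$ rows. Hence $r\ge n+1$.

*Step 2: the algebra $\hat L$.* In (4.1), take $SL(V)$-invariants of total weight $\ge0$. Since $\mathfrak t^*$ has weight $-1$, only weights $\ge0$ of $\bar H^*(\hat L)$ contribute. Let $q$ be the least degree in which such a weight occurs. By Lemma 4.1, these classes give a nonzero term $E_2^{0,q}$, and it survives. So $Q^{q-n}$ contains a nonzero invariant of weight $\ge n$. Step 1 gives $q\ge2n+1$.

*Step 3: the algebra $\mathfrak g$.* Let $q>0$ be least such that $H^q(\mathfrak g)_w\ne0$ for some $w\ge0$. The element $b$ has degree $n-1$ and weight $-n$. In weight $w$, the quotient of $C^*(\mathfrak g)\otimes\Lambda(b)$ by $C^*(\mathfrak g)$ has a filtration with quotients $b^jC^*(\mathfrak g)_{w+jn}$, where $j\ge1$. These have no cohomology in degrees $\le q$. So $H^q(\mathfrak g)_w$ injects into $H^q(\hat L)_w$, and $q\ge2n+1$. ∎

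**Proof of Theorem C.** Let $c_i\in R$ be the restriction to $\mathfrak{so}_n$ of the $i$th coefficient of the characteristic polynomial. Let $h_2,\dots,h_n$ be generators with $|h_i|=2i-1$ and $dh_i=c_i$. The theorems of Cartan and Chevalley [GHV] give quasi-isomorphisms
$$R\otimes\Lambda(h)\to(\mathcal W\otimes C^*(\mathfrak{sl}_n))_{\rm basic},\qquad \Omega(M)\otimes\Lambda(h)\to\Omega(P_{\mathbb C}),\tag{6.1}$$
linear over $R$ and $\Omega(M)$ respectively.

Begin the model (5.1) with the following generators.

- For each nonconstant monomial $h_I$ of degree $\le n$, take $u_I\mapsto h_Iu$. Set $Du_I=\sum_{i\in I}\pm c_iu_{I\setminus i}$, with the signs of $dh_I$ and with $u_\emptyset=u$.
- If $n$ is even, take $v\mapsto0$ of degree $2n-1$, with $Dv=u^2$.

The cohomology of the fibre of this partial model is $(\mathbb R\oplus\mathbb Ru)\otimes\Lambda(u_I:I\ne\emptyset)$. Its nonzero products of positive-degree classes have degree $\ge2n+3$. By Proposition 6.1, its map to $H^*(\mathfrak g)$ is an isomorphism through degree $2n$ and injective in degree $2n+1$. The same then holds for the map to $A$. So the model can be completed using generators of degree $\ge2n+1$.

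A generator $y$ contributes cochains on $\mathfrak s$ only in degrees $\ge|y|-n$. Thus, in degrees $\le N$, all cochains lie in the subcomplex involving only the $\mathbf u_I$, including $\mathbf u_\emptyset=\mathbf u$. This subcomplex therefore computes $H^{\le N}(\mathfrak s)$.

Equation (5.2) is linear on these variables. By Hodge theory, the cohomology of the subcomplex is free on the cohomology of its linear part. That linear part is the image of
$$\alpha\,h_I\longmapsto\int_M\alpha\wedge\mathbf u_I ,$$
where $\alpha$ is a form with distributional coefficients. This map preserves degree and, up to sign, differentials. Distributional and smooth forms have the same cohomology. The omitted monomials $h_I$ do not affect degrees $\le n$. We can therefore use (6.1).

- For $\mathfrak s$, the kernel consists of the 0-forms and exact 1-forms, with $I=\emptyset$. The linear cohomology is $H^{\ge1}(P_{\mathbb C})$.
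- For $\mathfrak s_H$, the kernel consists of the 0-forms and closed 1-forms. The linear cohomology is $H^{\ge2}(P_{\mathbb C})$.
- For $\mathfrak s_L$, we also include $\mathbf b$. The variables $(\mathbf b,\mathbf u)$ span an acyclic subcomplex. Dividing by it leaves the cohomology of $\Omega(P_{\mathbb C})/\Omega(M)$.

Theorem B now gives the three isomorphisms. Finally, $\int\alpha\wedge\mathbf u$ pulls back to a nonzero multiple of
$$\int_M\alpha\wedge\iota_{X_1}\cdots\iota_{X_j}\omega=\pm\int_M\alpha(X_1,\dots,X_j)\,\omega .\qquad∎$$

## 7. Infinite-dimensionality

We prove Theorem A(2), in both cases. This section is independent of Sections 2–6.

Let $G\subset SU(n)$ be the compact form of $\mathfrak g_0\otimes\mathbb C$, acting on $V^*_{\mathbb C}$. Relative cochains are the $\mathfrak g_0$-invariant alternating forms on $\mathfrak g/\mathfrak g_0$. Integrating characters gives Perchik's formula [P] and its volume-preserving analogue: for $0<|t|<1$,
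$$\chi(t):=\sum_w\chi_wt^w=\int_G\det(1-t^{-1}g^{-1})\,e^{\Phi(t,g)}\,dg,\tag{7.1}$$
where
$$\Phi(t,g)=-\sum_{k\ge1}\frac{f(t^k,g^k)}k,\qquad f(t,g)=\sum_{w\ge1}t^w\operatorname{tr}(g\,|\,\mathfrak g_w).$$

In the volume case, $\mathfrak g_w$ is the kernel of the surjection $S^{w+1}V^*\otimes V\to S^wV^*$. In the symplectic case, $\mathfrak g_w=S^{w+2}V^*$. Therefore
$$f(t,g)=\frac{a(t,g)}{\det(1-tg)}+e(t,g),\tag{7.2}$$
where $a=t^{-1}\operatorname{tr}g^{-1}-1$ or $a=t^{-2}$ respectively, and $e$ is a Laurent polynomial in $t$ with virtual characters as coefficients. In both cases $c:=a(1,1)>0$.

Put
$$\beta=\frac\pi{n+1},\qquad\sigma=1+i\tan\beta,\qquad\gamma=\cos^{n+1}\beta,\qquad\Gamma=c\,\gamma\,\zeta(n+1)>0 .$$
We will show that
$$\lim_{\varepsilon\to0^+}\varepsilon^n\log|\chi(e^{-\sigma\varepsilon})|=\Gamma .\tag{7.3}$$
From now on $t=e^{-\sigma\varepsilon}$. Since $\dim\mathfrak g_w=O(w^{n-1})$, we have uniformly in $\varepsilon$, $k$ and $g\in G$
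$$|\varepsilon^nf(t^k,g^k)|\le Ck^{-n}.\tag{7.4}$$

**Step 1: an inequality.** *If $\operatorname{Re}z_j=1$ for $j=1,\dots,n$, then $\operatorname{Re}(-1/\prod z_j)\le\gamma$. Equality holds only if all $z_j=\sigma$ or all $z_j=\bar\sigma$.*

Write $z_j=e^{i\varphi_j}/\cos\varphi_j$ with $|\varphi_j|<\pi/2$. The quantity equals $\prod_{j=0}^n\cos\varphi_j$, where $\varphi_0\equiv\pi-\sum_{j\ge1}\varphi_j$ modulo $2\pi$. If it is positive, we may take $|\varphi_0|<\pi/2$. The sum of the $n+1$ angles is an odd multiple of $\pi$, so their mean has absolute value at least $\beta$. The claim follows from strict concavity of $\log\cos$.

**Step 2: away from the identity.** *Let $B_\eta\subset\operatorname{Lie}G$ be the ball of radius $\eta>0$ in the Hilbert–Schmidt norm. Then*
$$\limsup_{\varepsilon\to0}\ \sup_{g\notin\exp(\varepsilon B_\eta)}\varepsilon^n\operatorname{Re}\Phi(t,g)<\Gamma .$$

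Take any sequence $(\varepsilon,g)$ with $\varepsilon\to0$, and fix $k$. Write the eigenvalues of $t^kg^k$ as $e^{-k\varepsilon z_j}$, with $\operatorname{Re}z_j=1$ and $|k\varepsilon\operatorname{Im}z_j|\le\pi$. Then $\varepsilon/(1-e^{-k\varepsilon z_j})=O(1/|z_j|)$. After passing to a subsequence, (7.2) leaves two possibilities.

- Some $z_j\to\infty$. Then $\varepsilon^nf(t^k,g^k)\to0$.
- All $z_j$ converge. Then $g^k\to1$, and $\varepsilon^nf(t^k,g^k)\to c/(k^n\prod\lim z_j)$.

By Step 1,
$$\limsup\operatorname{Re}\big(-\varepsilon^nf(t^k,g^k)\big)\le c\gamma k^{-n}.$$
By (7.4) we may sum over $k$, and obtain $\limsup\varepsilon^n\operatorname{Re}\Phi\le\Gamma$.

Suppose that $\varepsilon^n\operatorname{Re}\Phi\to\Gamma$. Then the term $k=1$ must attain its bound, so its $z_j$ are bounded. The condition $\det g=1$ forces $\sum z_j=n\sigma$ for small $\varepsilon$. Step 1 now gives $z_j\to\sigma$ for every $j$. Hence $g=\exp(\varepsilon X)$ with $X\to0$ in $\operatorname{Lie}G$. This proves the claim.

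**Step 3: near the identity.** Put $\Psi_\varepsilon(X)=\varepsilon^n\Phi(t,e^{\varepsilon X})$ for $X\in\mathfrak g_0\otimes\mathbb C$ with $\|X\|\le1/6$.

For $w\ge1$, the space $\mathfrak g_w$ consists of tensors of order $w+2\le3w$. So the eigenvalues of $e^{k\varepsilon X}$ on it have modulus at most $e^{kw\varepsilon/2}$, and (7.4) persists with a larger constant. Hence the $\Psi_\varepsilon$ are holomorphic and converge uniformly to
$$\Psi(X)=-\frac{c\,\zeta(n+1)}{\det(\sigma-X)} .$$
We have $\operatorname{Re}\Psi(0)=\Gamma$. For $X\in\operatorname{Lie}G$, which is traceless and skew-Hermitian,
$$\Psi(X)=\Psi(0)-\lambda\|X\|^2+O(\|X\|^3),\qquad\lambda=-\tfrac12c\,\zeta(n+1)\,\sigma^{-n-2}.$$
Here $\arg\lambda=-\beta$, so $\operatorname{Re}\lambda>0$.

Each $\Psi_\varepsilon$ is conjugation invariant and $\mathfrak g_0$ is simple. Thus $X=0$ is a critical point of $\Psi_\varepsilon$ for every $\varepsilon$. By Cauchy's estimates, the Hessians at $0$ converge and the third derivatives are uniformly bounded near $0$. So for small fixed $\eta$ and all small $\varepsilon$,
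$$\operatorname{Re}\big(\Psi_\varepsilon(X)-\Psi_\varepsilon(0)\big)\le-\tfrac12(\operatorname{Re}\lambda)\|X\|^2\qquad(X\in B_\eta).$$
Also, $\varepsilon^{-n}\det(1-t^{-1}e^{-\varepsilon X})\to\det(X-\sigma)$ uniformly on $B_\eta$.

Substitute $X=\varepsilon^{n/2}X'$ and apply dominated convergence. With $m=\dim G$, the part of (7.1) over $\exp(\varepsilon B_\eta)$ equals
$$\Big(C_G(-\sigma)^n(\pi/\lambda)^{m/2}+o(1)\Big)\ \varepsilon^{\,n+m+nm/2}\ \exp\big(\varepsilon^{-n}\Psi_\varepsilon(0)\big),$$
where $C_G>0$ is the Haar density at the identity. The leading constant is nonzero. By Step 2, the rest of the integral is exponentially smaller. This proves (7.3).

**Step 4: conclusion.** If $\log^+|\chi_w|=o(w^{n/(n+1)})$, then
$$|\chi(t)|\le\sum_w|\chi_w|e^{-\varepsilon w}\le\exp\big(o(\varepsilon^{-n})\big),$$
contradicting (7.3). This proves the growth estimate. In particular, $H^*(\mathfrak g,\mathfrak g_0)_w\ne0$ for infinitely many $w$.

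For each such $w$, consider the Hochschild–Serre spectral sequence
$$E_2^{i,j}=H^i(\mathfrak g,\mathfrak g_0)_w\otimes H^j(\mathfrak g_0)\ \Longrightarrow\ H^{i+j}(\mathfrak g)_w .$$
The nonzero term $E_2^{i,0}$ with least $i$ survives. So $H^*(\mathfrak g)_w\ne0$ for infinitely many $w$. ∎

Together, the two parts of Theorem A show that $H^q(\mathfrak g)\ne0$ for infinitely many $q$.

## References

- [BS] R. Bott, G. Segal, *The cohomology of the vector fields on a manifold*, Topology 16 (1977).
- [F] D. B. Fuchs, *Finite dimensionality of homologies of the Lie algebra of Hamiltonian vector fields on the plane*, Funct. Anal. Appl. 19 (1985), 305–310.
- [FHT] Y. Félix, S. Halperin, J.-C. Thomas, *Rational Homotopy Theory*, Springer, 2001.
- [FKK] B. Feigin, A. Kanel-Belov, A. Khoroshkin, *On Noetherianity of tensor modules and homology of subalgebras of vector fields*, arXiv:2211.08510.
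- [FRS] D. Fiorenza, C. Rogers, U. Schreiber, *$L_\infty$-algebras of local observables from higher prequantum bundles*, Homology Homotopy Appl. 16 (2014).
- [GF] I. M. Gelfand, D. B. Fuks, *Cohomologies of the Lie algebra of tangent vector fields of a smooth manifold*, Funct. Anal. Appl. 3 (1969).
- [GHV] W. Greub, S. Halperin, R. Vanstone, *Connections, Curvature, and Cohomology*, vol. III, Academic Press, 1976.
- [GKF] I. M. Gelfand, D. I. Kalinin, D. B. Fuks, *Cohomology of the Lie algebra of Hamiltonian formal vector fields*, Funct. Anal. Appl. 6 (1972), 193–196.
- [GS] V. Guillemin, S. Shnider, *Some stable results on the cohomology of the classical infinite-dimensional Lie algebras*, Trans. AMS 179 (1973), 275–280.
- [H1] A. Haefliger, *Sur la cohomologie de l'algèbre de Lie des champs de vecteurs*, Ann. Sci. ENS 9 (1976).
- [H2] A. Haefliger, *Rational homotopy of the space of sections of a nilpotent bundle*, Trans. AMS 273 (1982).
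- [HK] B. Hennion, M. Kapranov, *Gelfand–Fuchs cohomology in algebraic geometry and factorization algebras*, arXiv:1811.05032.
- [JRV] B. Janssens, L. Ryvkin, C. Vizman, *Universal central extension of the Lie algebra of exact divergence-free vector fields*, arXiv:2409.05182.
- [JV] B. Janssens, C. Vizman, *Universal central extension of the Lie algebra of Hamiltonian vector fields*, arXiv:1506.00692.
- [KM] D. Kotschick, S. Morita, *The Gel'fand–Kalinin–Fuks class and characteristic classes of transversely symplectic foliations*, arXiv:0910.3414.
- [Ma] B. Malgrange, *Ideals of Differentiable Functions*, Oxford University Press, 1966.
- [Mc] D. McDuff, *Some canonical cohomology classes on groups of volume preserving diffeomorphisms*, Trans. AMS 275 (1983), 345–356.
- [P] J. Perchik, *Cohomology of Hamiltonian and related formal vector field Lie algebras*, Topology 15 (1976), 395–404.
- [R] C. Rogers, *$L_\infty$-algebras from multisymplectic geometry*, Lett. Math. Phys. 100 (2012).
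- [SS] H. Sati, U. Schreiber, *Lie $n$-algebras of BPS charges*, arXiv:1507.08692.
- [V] J. Vey, *Sur la cohomologie des champs de vecteurs symplectiques formels*, C. R. Acad. Sci. Paris 280 (1975).
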